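\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{ml}{Main Lemma}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{On Brjuno type Siegel disks of the sine family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zhang proved that the Siegel disk of $e^{2\pi i\theta}\sin z$ is a Jordan domain with $\pm\pi/2$ on its boundary when the continued fraction of $\theta$ satisfies $\log a_n=O(\sqrt n)$. We prove that it is a Jordan domain whenever it exists, and that its boundary contains $\pm\pi/2$ if and only if $\theta$ is a Herman number. The proof uses no surgery. Its starting point is a lower bound for the multiplier of a postcritically finite map in terms of the size of the postcritical set.
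\end{abstract}

\maketitle

\section{Introduction}

Let $\theta=[a_1,a_2,\dots]$ be an irrational number in $(0,1)$ and let $f_\theta(z)=e^{2\pi i\theta}\sin z$. When $f_\theta$ is linearizable at the origin, we denote its Siegel disk by $\Delta_\theta$. Two questions, which for rational maps go back to Douady, Sullivan and Herman, can be asked about it.

\medskip
Q1. Is $\Delta_\theta$ always bounded by a Jordan curve in $\CC$?

Q2. For which $\theta$ does $\partial\Delta_\theta$ contain a critical point?
\medskip

Zhang showed that $\partial\Delta_\theta$ is a Jordan curve through $\pm\pi/2$, first for bounded type \cite{Zh1} and then for David type, that is, for $\log a_n=O(\sqrt n)$ \cite{Zh2}. The second result extends the trans-quasiconformal surgery of Petersen and Zakeri \cite{PZ}. For quadratic polynomials, Shen \cite{Sh} carried out this surgery under a slightly weaker growth condition. Surgery of this kind always puts a critical point on the boundary, so it cannot be expected to reach all rotation numbers.

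A second approach is renormalization. Shishikura and Yang \cite{SY} and Cheraghi \cite{Ch} answered both questions for quadratic polynomials and for the Inou--Shishikura class when all the $a_n$ exceed a large constant. Such $\theta$ form a set of measure zero. Dudko and Lyubich \cite{DL} obtained a priori bounds for all neutral quadratic polynomials, and Dudko, Luo and R.~Zhang \cite{DLZ} extended them to a class of polynomials of higher degree. As far as we know, Q1 has remained open for the sine family outside the David type and high type classes.

We answer both questions for every rotation number.

\begin{thm}\label{thm1}
Let $0<\theta<1$ be irrational.
\begin{itemize}
\item[1.] $f_\theta$ is linearizable at $0$ if and only if $\theta$ is a Brjuno number.
\item[2.] For every Brjuno number $\theta$, the disk $\Delta_\theta$ is bounded and $\partial\Delta_\theta$ is a Jordan curve.
\item[3.] If $\theta$ is a Herman number, this curve contains the critical points $\pm\pi/2$ and no others. Otherwise it contains no critical point.
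\end{itemize}
\end{thm}

David type numbers are Diophantine, hence Herman, so this contains the theorem of \cite{Zh2}. The first assertion is the analogue of Yoccoz's theorem for quadratic polynomials \cite{Y1}. We include it because it comes out of the proof.

Only the last step of the proof uses a special feature of the sine. For quadratic polynomials that step can be replaced by a theorem of \cite{DL}, which gives the following.

\begin{thm}\label{thm2}
For every Brjuno number $\theta$, the Siegel disk of $e^{2\pi i\theta}z+z^2$ is a Jordan domain. Its boundary contains the critical point if and only if $\theta$ is a Herman number.
\end{thm}

Lim \cite{Li} has announced a proof of Theorem~\ref{thm2} by sector renormalization, together with a description of the postcritical set, which we do not attempt. Theorem~\ref{thm1} does not depend on \cite{DL} or \cite{Li}.

Several ideas below are borrowed. Passing to the quotient by $z\mapsto z^2$ is taken from \cite{Zh2}. Buff and Ch\'eritat \cite{BC} studied Siegel disks by uniformizing the complement of a finite set that moves holomorphically; their set consists of periodic points, while ours is a piece of the critical orbit. The half-planes $U_n$ of \S5 play the part of the pseudo-Siegel disks of \cite{DL}. The recursion for heights in \S3 is a variant of Yoccoz's \cite{Y2}, and recursions of this type were applied to Siegel boundaries in \cite{SY,Ch}.

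\section{Outline of the proof of Theorem 1}

We write $\HH$ for the upper half-plane, $d$ for its hyperbolic distance, $B(w,R)$ for hyperbolic balls, and $T(w)=w+1$. The \emph{height} of $w=x+iy$ is $y$. The letters $C,c$ denote positive constants that may change from line to line. These, and the constants in $\lesssim$, $\asymp$ and $O(\cdot)$, are absolute unless a subscript indicates otherwise.

A holomorphic map $\Phi:\HH\to\HH$ commuting with $T$ is called \emph{periodic}. By the Schwarz lemma, $\Phi(w)-w$ then has a limit at $i\infty$, and
\begin{equation}\label{per}
u_\Phi:=\im\Phi-y\ge0,\qquad |\Phi'-1|\le u_\Phi/y .
\end{equation}
The harmonic function $u_\Phi$ has the same mean on all horizontal lines. It obeys the maximum and minimum principles in each half-plane $\{y\ge y_0\}$.

For $\tau\in\CC$ let
$$g_\tau(z)=e^{2\pi i\tau}\sin^2\!\sqrt z,\qquad v_1=e^{2\pi i\tau},\qquad v_{j+1}=g_\tau(v_j).$$
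This entire function has the following properties.
\begin{itemize}
\item[(S1)] It is a covering over $\CC\setminus\{0,v_1\}$.
\item[(S2)] Every preimage of $v_1$ is a simple critical point.
\item[(S3)] Every nonzero preimage of $0$ is a simple critical point.
\end{itemize}
Let $\alpha$ be the fractional part of $2\theta$ and $g=g_\alpha$. Since $f_\theta(z)^2=g(z^2)$, the map $f_\theta$ has a Siegel disk at $0$ exactly when $g$ has one, say $D$. In that case $\Delta_\theta=\{z:z^2\in D\}$.

In \S3 we collect the arithmetic. In \S4 we show that $0,v_1,\dots,v_N$ are distinct whenever $\im\tau>-c/N^2$. This allows us, in \S5, to compare the first $N$ points of the critical orbit of $g$ with those of the attracting map $g_{\alpha+i/N^2}$, whose geometry is visible in the Koenigs coordinate.

Let $q_n$ be the denominators of the convergents of $\alpha$, and $N_n=12(q_n+q_{n-1})$. We put cone points of order two at $v_1,\dots,v_{N_n}$ in $\CC^*$ and uniformize the resulting orbifold by $\HH$, with $i\infty$ corresponding to $0$. Let $\rho_n$ be the density of its hyperbolic metric, and $h_n(\zeta)$ the largest height of a lift of $\zeta$. Set
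\begin{equation}\label{sigma}
\sigma_n=\max(1,\varepsilon N_nh_n)\,\rho_n ,
\end{equation}
where $\varepsilon>0$ is a small absolute constant. In \S6 we estimate the maps between consecutive uniformizations and fix $\varepsilon$.

These estimates concern finitely many points at a time. They do not prevent the Siegel disk from sending out long thin tentacles. That is the role of the following statement.

\begin{ml}
There is an absolute constant $\kappa<1$ with the following property. If $g$ has a Siegel disk $D$, then for every $n\ge3$ and $\zeta\in D\setminus\{0\}$ there is an integer $0\le b\le6q_n$ such that
$$\sigma_{n-1}(\zeta)\le\kappa\,\sigma_n(g^b(\zeta))\,|(g^b)'(\zeta)| .$$
\end{ml}

In \S7 we deduce Theorem~\ref{thm1} from the Main Lemma. The Main Lemma and Theorem~\ref{thm2} are proved in \S8.

\section{Brjuno numbers and Herman numbers}

Let $\alpha_0=\alpha$, and let $\alpha_{n+1}$ be the fractional part of $1/\alpha_n$. Let $p_n/q_n$ be the convergents of $\alpha$, with $q_0=1$. Put
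$$\ell_n=|q_n\alpha-p_n|=\alpha_0\cdots\alpha_n,\qquad \ell_{-1}=1,\qquad M_n=q_n+q_{n-1}.$$
Thus $N_n=12M_n$. From now on $n\ge2$. We recall that $1/(2q_n)<\ell_{n-1}<1/q_n$, that $q_{n+2}\ge2q_n$, and that $\operatorname{dist}(j\alpha,\ZZ)\ge\ell_{n-1}$ for $0<j<q_n$. Also
$$12q_n\le N_n\le24q_n,\qquad N_n-N_{n-1}\ge6q_n,\qquad N_{n+1}\ge\tfrac32N_n .$$
A \emph{window} is a set of $M_n$ consecutive integers.

\begin{lem}\label{chain}
Let $z_j\in\CC$ be indexed by a window. Suppose that $|z_{j+q_k}-z_j-p_k|\le\delta$ for $k\in\{n-1,n\}$ whenever both indices lie in the window. Then $\delta\ge1/M_n$, and every closed interval of length $\delta$ contains the real part of a point of $\{z_j\}+\ZZ$.
\end{lem}

\begin{proof}
From $j$ go to whichever of $j+q_{n-1}$ and $j-q_n$ lies in the window. This is a cyclic permutation, which uses the first step $q_n$ times and the second $q_{n-1}$ times. Since $q_np_{n-1}-q_{n-1}p_n=\pm1$, we obtain a chain in $\{z_j\}+\ZZ$ from $z_j$ to $z_j\pm1$, with $M_n$ steps of length at most $\delta$.
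\end{proof}

Let $\mathcal B(\alpha)=\sum_{k\ge0}\ell_{k-1}\log(1/\alpha_k)$. The number $\alpha$ is \emph{Brjuno} if $\mathcal B(\alpha)<\infty$. Equivalently, every holomorphic germ with multiplier $e^{2\pi i\alpha}$ is linearizable \cite{Y1}. It is \emph{Herman} if every analytic circle diffeomorphism with rotation number $\alpha$ is analytically linearizable. Taking second iterates, and lifting by $z\mapsto z^2$, one sees that each property holds for $\theta$ if and only if it holds for $2\theta$.

Define $E_\alpha(y)=e^y$ for $y\le\log(1/\alpha)$, and $E_\alpha(y)=(y-\log(1/\alpha)+1)/\alpha$ otherwise. Yoccoz \cite[\S2.5]{Y2} proved that a Brjuno number $\alpha$ is Herman if and only if for every $m\ge0$ there is $k\ge m$ with
$$E_{\alpha_{k-1}}\circ\dots\circ E_{\alpha_m}(0)\ge\mathcal B(\alpha_k).$$

We now define model heights. Let
$$L_k(t)=\log\bigl(2+\min(t,\ell_{k-1})/\ell_k\bigr).$$
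Given $\nu$ and $t>0$, define $t_k=t_k^\nu(t)$ for $k\le\nu$ by
$$t_\nu=t,\qquad t_k=t_{k+1}+\ell_{k-1}L_k(t_{k+1}).$$
These numbers increase with $t$ and with $\nu$. Put $t_k(t)=\lim_{\nu\to\infty}t_k^\nu(t)$ and $t_k(0)=\inf_{t>0}t_k(t)$. Note that $t_k(0)>0$.

\begin{lem}\label{model}
If $\alpha$ is not Brjuno, then $t_2(1)=\infty$. If $\alpha$ is Brjuno, then $t_k(0)\to0$. If $\alpha$ is Brjuno but not Herman, then $t_k(0)/\ell_{k-1}\to\infty$.
\end{lem}

\begin{proof}
We have $L_k(t)\le\log(2+1/\alpha_k)$, with equality for $t\ge1$. This gives the first two assertions.

In the third case there is $m$ such that $y_k=E_{\alpha_{k-1}}\circ\dots\circ E_{\alpha_m}(0)$ satisfies $y_k<\mathcal B(\alpha_k)$ for all $k\ge m$. Since $E_{\alpha_k}(y)\ge y+1$, we have $y_k\to\infty$. Fix $t>0$ and put $s_k=t^\nu_k(t)/\ell_{k-1}$. Then
$$s_k=\alpha_ks_{k+1}+\log\bigl(2+\min(s_{k+1},1/\alpha_k)\bigr)\ge E_{\alpha_k}^{-1}(s_{k+1}).$$
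For large $\nu$ we have $s_\nu\ge y_\nu$, because $\ell_{\nu-1}\mathcal B(\alpha_\nu)\to0$. Hence $s_k\ge y_k$ for $m\le k\le\nu$, and so $t_k(0)\ge\ell_{k-1}y_k$.
\end{proof}

\section{The multiplier of a postcritically finite map}

\begin{pro}\label{mult}
If two of the points $0,v_1,\dots,v_N$ coincide for $g_\tau$, then $\im\tau\le-c/N^2$.
\end{pro}

\begin{proof}
The set $P=\{0,v_1,\dots,v_N\}$ is forward invariant, and $X=\CC\setminus P$ has hyperbolic area at most $2\pi N$. Let $\pi:\HH\to X$ be a universal covering with $\pi(w)\sim re^{2\pi iw}$ at $i\infty$, and let $\Gamma\ni T$ be its deck group. By (S1), the branch of $g_\tau^{-1}$ fixing $0$ lifts to a periodic map $G$ with
$$g_\tau\circ\pi\circ G=\pi,\qquad G(w)=w-\tau+o(1).$$
The function $u=u_G$ has mean $\epsilon=-\im\tau$. It is positive, since otherwise $G$ would be a translation and we would have $g_\tau^{-1}(P)\subset P$.

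Let $h\le1$ be the least number such that $\pi$ is injective on $\{y>h\}$ modulo $\ZZ$. Comparing areas gives $1/h\le2\pi N$. There are points $w_0$ and $w_0'=\gamma_0w_0$ of height $h$ with $\gamma_0\in\Gamma\setminus\langle T\rangle$. We assume that $\epsilon\le\eta h^2$, and reach a contradiction if $\eta$ is a small absolute constant.

On $\{y\ge h/4\}$, Poisson's formula gives $u\lesssim\eta h$, and \eqref{per} gives $|G'-1|\lesssim\eta$. So $G$ has an inverse branch $F$ on $\{y\ge h/3\}$. It commutes with $T$, and $\pi F=g_\tau\pi$. Suppose that $w_k=F^k(w_0)$ and $w_k'=F^k(w_0')$ are defined and have heights at least $h/2$ for all $k\le K$.

Near $w_0$ we have $\pi F^k\gamma_0=\pi F^k$, so $F^k\gamma_0=\gamma_kF^k$ for some $\gamma_k\in\Gamma$. As $F$ is injective, $\gamma_k\notin\langle T\rangle$. By analytic continuation,
$$G^{k-j}\gamma_k=\gamma_jG^{k-j}\quad\text{on }\HH,\qquad j<k\le K.$$
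If $\gamma_j=T^a\gamma_kT^b$, then $\gamma_k$ conjugates $T^bG^{k-j}$ to $T^{-a}G^{k-j}$. Under both maps the heights along every orbit tend to infinity. So $\gamma_k$ would fix $\infty$, which is false.

It follows that the horoballs $\gamma_k^{-1}\{y>h\}$ are pairwise disjoint, even modulo $\ZZ$. The $k$-th of them is within distance $\log2$ of $w_k$. Hence a ball of radius $1$ meets $w_k+\ZZ$ for only a bounded number of $k$. This gives $K\lesssim1/h$ and, by Harnack's inequality,
$$h-\im w_K=\sum_{k=1}^Ku(w_k)\lesssim\frac1h\int_0^1u(x+ih)\,dx=\frac\epsilon h\le\eta h .$$
The same estimate holds for $w_K'$. So $w_{K+1}$ and $w'_{K+1}$ also have heights at least $h/2$. The construction therefore never stops, which contradicts $K\lesssim1/h$.
\end{proof}

\section{Bounds for the critical orbit}

Let $\tau=\alpha+it$ with $t\ge0$. By Proposition~\ref{mult}, the points $v_j$ are distinct and nonzero. Let $X_N$ be the orbifold $\CC^*$ with cone points of order two at $v_1,\dots,v_N$. Its hyperbolic area is $\pi N$. Let $\pi_N:\HH_N\to X_N$ be its universal covering, where $\HH_N$ is a copy of $\HH$. We normalize it by $\pi_N(w)\sim r_Ne^{2\pi iw}$ with $r_N>0$, and call its deck group $\Gamma_N$.

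By (S1) and (S2), the identity and the branch of $g_\tau^{-1}$ fixing $0$ lift to periodic maps $\iota,G:\HH_N\to\HH_{N-1}$ with
$$\pi_{N-1}\circ\iota=\pi_N,\qquad g_\tau\circ\pi_{N-1}\circ G=\pi_N .$$
We choose them so that $\iota(w)-w$ and $G(w)-w+\tau$ both tend to $\frac i{2\pi}\log(r_{N-1}/r_N)$ at $i\infty$. Then $\iota G=G\iota$. The map $\iota^s:\HH_N\to\HH_{N-s}$ is a regular branched covering. It is ramified, with order two, exactly over the lifts of the $v_j$ with $N-s<j\le N$.

We next single out a lift of each $v_j$. Suppose first that $t>0$, and put $\lambda=e^{2\pi i\tau}$. Let $\{|z|<r\}$ be the largest disk on which the inverse $\chi$ of the Koenigs coordinate is univalent. The set $\chi(\{|z|\le|\lambda|r\})$ contains $v_1$, since otherwise (S1) would extend $\chi$ further. By (S2), $v_1$ is not in $\chi(\{|z|<|\lambda|r\})$. So there is a map $\psi:\HH\to\CC^*$, of period $1$ and injective modulo $\ZZ$, such that
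$$\psi(z+\tau)=g_\tau(\psi(z)),\qquad \psi(j\tau)=v_j\quad(j\ge1).$$
It depends continuously on $t$, and $\psi(z)\sim\beta e^{2\pi iz}$ for some $\beta\ne0$. Choose $\log\beta$ continuously in $t$. Lift $\psi$ near $i\infty$ to the map $z+\frac1{2\pi i}\log(\beta/r_N)+o(1)$ into $\HH_N$, and continue this lift down the vertical line to $j\tau$. Call the endpoint $w_j\in\HH_N$, for $1\le j\le N$. Then
\begin{equation}\label{lifts}
\iota(w_j)=w_j\quad(j<N),\qquad G(w_j)=w_{j-1}\quad(j>1).
\end{equation}
The orbifolds vary continuously for $t\ge0$. So the points $w_j$ extend continuously to $t=0$, and \eqref{lifts} persists.

From now on $\tau=\alpha$ unless stated otherwise, and we write $q=q_n$ and $M=M_n$.

\begin{lem}\label{edges}
Let $N\le40q$, $k\in\{n-1,n\}$ and $1\le j\le N-q_k$. Then $d(w_{j+q_k},w_j+p_k)\lesssim1$ in $\HH_N$.
\end{lem}

\begin{proof}
Consider first $\tau_*=\alpha+i/q^2$. By \eqref{lifts} and the Schwarz lemma for $G^q$, it suffices to treat $N\le41q$ and $j>q$. The points $j\tau_*+p_k$ and $(j+q_k)\tau_*$ then have heights in $[1/q,41/q]$, and their real parts differ by at most $1/q$. Join them by going up to height $42/q$, across, and down. The image of this path under $\psi$ lifts to a path from $w_j+p_k$ to $w_{j+q_k}$.

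Distinct points of the lattice $\ZZ+\tau_*\ZZ$ are at least $1/(2q)$ apart. Apply the Schwarz lemma to $\psi$ on disks containing either no lattice point, or just one at the center. It shows that along our path the pullback of the metric of $X_N$ has density at most $Cq(1+(q\delta)^{-1/2})$, where $\delta$ is the distance to the lattice. So the path has bounded length, and the lemma holds at $\tau_*$.

By Proposition~\ref{mult}, the points $v_1,\dots,v_N$ move holomorphically in $\CC^*$ over the half-plane $\im\tau>-c/N^2$. The hyperbolic distance from $\tau_*$ to $\alpha$ in this half-plane is bounded. Extend the motion to the sphere by S{\l}odkowski's theorem \cite{Sl}, and lift it. We obtain a $C$-quasiconformal homeomorphism of $\HH$ which commutes with $T$ and sends each $w_j(\tau_*)$ to $w_j(\alpha)$. Such a map sends bounded distances to bounded distances.
\end{proof}

We shall use the following consequence of the Margulis lemma.
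\begin{itemize}
\item[(M)] There is an absolute constant $\mu>0$ such that a ball of radius $\mu$ in $\HH_N$ contains lifts of at most two cone points.
\end{itemize}
Indeed, the half-turns about points of such a ball generate an elementary group, which has at most two conjugacy classes of involutions.

\begin{lem}\label{heights}
Let $5q\le N\le30q$. The following hold in $\HH_N$.
\begin{itemize}
\item[1.] $\im w_j\asymp1/q$ for all $j\le N$. As $j$ runs through any window in $[1,N]$, the points $w_j+\ZZ$ come within $O(1/q)$ of every real number.
\item[2.] $\im\gamma w\lesssim1/(q^2\im w)$ for all $w\in\HH$ and $\gamma\in\Gamma_N\setminus\langle T\rangle$.
\end{itemize}
\end{lem}

\begin{proof}
Write $y_{j,N}$ for the height of $w_j\in\HH_N$. By \eqref{per} and \eqref{lifts},
$$y_{j',N'}\le y_{j,N}\qquad\text{if }0\le j'-j\le N'-N .$$
Apply Lemmas~\ref{edges} and~\ref{chain} to the window $[j,j+M)$ in $\HH_{N+M}$. One of its points must have height $\gtrsim1/q$, and so $y_{j,N}\gtrsim1/q$.

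The half-turn about a point of height $y$ has lower left entry $\pm1/y$. By Shimizu's lemma, no lift of a cone point has height above $1$. By (M), at most $C/y$ cone points have a lift of height at least $y$. For $M\le j\le N-M$, it follows that some $j'$ in the window $(j-M,j]$ has $y_{j',N-M}\lesssim1/q$. Hence $y_{j,N}\lesssim1/q$. Every other index is at most two steps of size $q$ away from such a $j$, so Lemma~\ref{edges} extends the bound to all $j\le N$. The density statement now follows from Lemmas~\ref{edges} and~\ref{chain}.

Let $y^*$ be the largest height of a lift of a cone point. Let $\gamma\in\Gamma_N$ have lower left entry $c_\gamma\ne0$. Apply $\gamma$ to a point of $\{w_j\}+\ZZ$ within $O(1/q)$ of its pole. The image has height $\gtrsim q/c_\gamma^2$, so $c_\gamma^2\gtrsim q/y^*$. Taking for $\gamma$ the half-turn about a lift of height $y^*$ gives $y^*\lesssim1/q$. Therefore $|c_\gamma|\gtrsim q$ in general. Finally, $\im\gamma w\le1/(c_\gamma^2\im w)$.
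\end{proof}

For $k\in\{n-1,n\}$ define a function of period $1$ on $\HH_N$ by
$$\xi_k=G^{q_k}-\iota^{q_k}+p_k .$$

\begin{lem}\label{near}
Let $7q\le N\le30q$, $0\le s\le2q$ and $a>0$. On $\{y\ge a/q\}\subset\HH_N$, the functions $u_{\iota^s}$, $u_{G^s}$, $|\xi_{n-1}|$ and $|\xi_n|$ are all $O_a(1/q)$.
\end{lem}

\begin{proof}
Each point of the line $y=a/q$ is at distance $O_a(1)$ from an integer translate of some $w_j$ with $2q<j\le2q+M$. On this line the bounds follow from \eqref{lifts}, Lemmas~\ref{edges} and~\ref{heights}, and the Schwarz lemma. Above it they follow from the maximum principle.
\end{proof}

We call $\HH_{N_n}$ \emph{level $n$}, and write $\Pi_n=\pi_{N_n}$. For an absolute constant $C_0\ge1$, let $U_n=\{y\ge C_0/N_n\}$. A point of level $n$ is \emph{high} if its height is at least $2C_0/N_n$.

\begin{cor}\label{rot}
If $C_0$ is large enough, the following hold.
\begin{itemize}
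\item[1.] $\Pi_n$ is injective on $U_n$ modulo $\ZZ$. Each point of $U_n$ is a highest lift of its projection.
\item[2.] For $0\le s\le24q$ there is a holomorphic map $F_n^s:U_n\to\HH$ with $\Pi_nF_n^s=g^s\Pi_n$ and $F_n^s(w)=w+s\alpha+o(1)$ at $i\infty$. It satisfies $|(F_n^s)'|\le2$ and $|\im F_n^s-y|\le C_0/N_n$.
\item[3.] $|F_n^{q_k}(w)-w-p_k|\lesssim1/N_n$ for $w\in U_n$ and $k\in\{n-1,n\}$.
\item[4.] If $w$ is high, the points $F_n^s(w)+\ZZ$ with $0\le s<M$ come within $O(1/N_n)$ of every point of the horizontal line through $w$.
\end{itemize}
\end{cor}

\begin{proof}
The first assertion follows from Lemma~\ref{heights}. Let $s\le2q$. By Lemma~\ref{near} and \eqref{per}, the maps $\iota^s$ and $G^s$ change heights by $O(1/q)$ on $\{y\ge1/q\}$, and their derivatives there are $1+O(1/(qy))$. So they are univalent on a half-plane $\{y>C/q\}$, which we take to contain $U_n$. Define $F_n^s=(G^s)^{-1}\circ\iota^s$. For larger $s$, compose at most twelve such maps. This gives the second assertion, and the bounds on $\xi_k$ give the third. The fourth follows from Lemma~\ref{chain}.
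\end{proof}

\section{Passing from one level to the next}

Let $Y_n=\iota^{N_{n+1}-N_n}$ be the map from level $n+1$ to level $n$, and let $u_n=u_{Y_n}$. The \emph{image} of a point at a lower level means its image under a composition of these maps.

\begin{lem}\label{lower}
If $\im w\ge a/N_{n+1}$, then $u_n(w)\gtrsim_a\ell_{n-1}L_n(\im w)$.
\end{lem}

\begin{proof}
Put $K=N_{n+1}\im w$ and $A=N_{n+1}/N_n$. We must show that $u_n(w)\gtrsim_aq^{-1}\log(2+\min(K,A))$.

The derivative of $Y_n$ vanishes at $w_j$ for $N_{n+1}-M_{n+1}<j\le N_{n+1}$. By \eqref{per}, $u_n\gtrsim1/N_{n+1}$ at these points. Harnack's inequality and the minimum principle give $u_n\gtrsim_a1/N_{n+1}$ for $K\ge a$. This suffices if $A\le K_0$, where $K_0$ is a large absolute constant. If $A>K_0$, the same two principles reduce the claim to the range $K_0\le K\le A$.

Choose an absolute constant $a_0>0$ such that all the $w_j$ at level $n$ have height at least $2a_0/q$. Let $V=\{y>a_0/q\}$, and consider $\xi_n$ on level $n$. It is $O(1/q)$ on $V$.

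Let $w'$ lie on the vertical half-line above $w$. Lemma~\ref{near} at level $n+1$ gives
$$d\bigl(G^q(w')+p_n,\iota^q(w')\bigr)\lesssim1/K .$$
Since $G$ and $\iota$ commute, the Schwarz lemma gives the same bound with $z=Y_n(w')$ in place of $w'$. Therefore
\begin{equation}\label{small}
|\xi_n(z)|\lesssim(\im z)/K\qquad\text{if }z\in V .
\end{equation}
Put $\eta=q\im Y_n(w)$. The curve traced by $z$ tends to $i\infty$. Let $\Sigma$ be its part after the last point $z_0$ of height $\max(\eta,2a_0)/q$. The function $\chi(z)=\xi_n(z)/(z-\re z_0)$ is $O(1)$ on $V$. By \eqref{small} it is $O(1/K)$ on $\Sigma$.

Let $2q<j\le2q+M$, and apply (M) to the three points $w_j$, $w_{j-q}+p_n$ and $w_{j-2q}+2p_n$ of $\HH_{N_n-q}$. We find that $|\xi_n|\gtrsim1/q$ at $w_j$ or at $w_{j-q}+p_n$. By Lemma~\ref{heights}, there is therefore a point $z_1$ with
$$\im z_1\ge2a_0/q,\qquad|z_1-\re z_0|\lesssim1/q,\qquad|\chi(z_1)|\gtrsim1 .$$
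The hyperbolic distance in $V$ from $z_1$ to $z_0$ is at most $\log(1+\eta)+C$. By Beurling's projection theorem, the harmonic measure of $\Sigma$ at $z_1$ in $V\setminus\Sigma$ is $\gtrsim1/(1+\eta)$. The two-constants theorem now gives $\log K\lesssim1+\eta$. Since $\im w\le1/N_n$ and $K\ge K_0$, the lemma follows.
\end{proof}

\begin{lem}\label{upper}
\begin{itemize}
\item[1.] If $\im w\ge a/N_{n+1}$, then $|Y_n'(w)-1|\lesssim_a1/(N_n\im w)$.
\item[2.] Away from the cone points, $h_n\rho_n\le(h_{n+1}+C/N_n)\,\rho_{n+1}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $Z$ be the set of critical values of $Y_n$, and $H$ the largest height of a point of $Z$. We first show that every point of the strip $0\le y\le H$ is within $O(1/q)$ of $Z$.

The set $Z$ is the union of the $\Gamma_{N_n}$-orbits of the points $z_j=Y_n(w_j)$ with $N_n<j\le N_{n+1}$. By Lemma~\ref{lower}, $\im z_j\gtrsim1/q$. By Lemma~\ref{heights}, the points of $Z$ outside $\{z_j\}+\ZZ$ then have height $O(1/q)$.

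We have $G^s(z_j)=\iota^s(z_{j-s})$ for $s\le2q$. By Lemma~\ref{near}, the heights of the $z_j$ in one window differ by $O(1/q)$. If they are all high, then $z_j=F_n^s(z_{j-s})$ within that window. By Corollary~\ref{rot}, their integer translates are then $O(1/q)$-dense along a horizontal line. For the first window, $N_n<j\le N_n+M$, the $z_j$ are the images of the $w_j\in\HH_{N_n+M}$. By Lemmas~\ref{chain} and~\ref{edges}--\ref{near}, they have height $\asymp1/q$, and their translates are $O(1/q)$-dense along the real axis. Sliding the window proves the density of $Z$ in the strip.

Now take any $w\in\HH$, and put $r=C/q+\max(0,\im Y_n(w)-H)$. There are three points of $Z$ within $O(r)$ of $Y_n(w)$ and at mutual distances at least $r$. The map $Y_n$ is totally ramified over them. The plane with three cone points of order two is a hyperbolic orbifold, so the Schwarz lemma gives $|Y_n'(w)|\im w\lesssim r$.

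On $\{y>H\}$, the map $Y_n$ has an inverse branch commuting with $T$. By \eqref{per}, this branch lowers heights by at most $H$. Hence
\begin{equation}\label{bloch}
|Y_n'(w)|\im w\lesssim1/q+h_{n+1}(\Pi_{n+1}(w)).
\end{equation}
If $\im w\ge a/N_{n+1}$, the last term is $O_a(\im w)$ by Lemma~\ref{heights}. Let $y_1=2C_0/N_n$. We have proved the first assertion for $\im w\le2y_1$, and also that $|Y_n'|\lesssim1$ on $\{y\ge y_1/2\}$.

Let $w$ have height $y_1$, and put $\omega_s=F_{n+1}^s(w)$. By Corollary~\ref{rot} at level $n+1$,
$$\omega_{s+q_k}-\omega_s-p_k=O(1/N_{n+1})\qquad\text{for }k=n,\ n+1 .$$
Since $q_{n+1}-q_{n-1}$ is a multiple of $q_n$, it follows that $\omega_{s+q_{n-1}}-\omega_s-p_{n-1}=O(1/q)$ for $s<M$. By Lemma~\ref{chain}, the points $\omega_s+\ZZ$ with $0\le s<M$ are $O(1/q)$-dense along the line $y=y_1$. On the other hand $Y_n(\omega_s)=F_n^s(Y_n(w))$, and this point has height $\im Y_n(w)+O(1/q)$. So $u_n$ has oscillation $O(1/q)$ on that line, and hence above it. The gradient estimate for harmonic functions gives the first assertion for $\im w\ge2y_1$.

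For the second assertion, let $w$ be a lift of $\zeta$ such that $Y_n(w)$ is a highest lift at level $n$. Then $h_n\rho_n/\rho_{n+1}$ at $\zeta$ equals $|Y_n'(w)|\im w$. If $h_{n+1}(\zeta)\le y_1$, apply \eqref{bloch}. Otherwise we may take $w$ of height $h_{n+1}(\zeta)$, because then $Y_n(w)\in U_n$. In this case apply the first assertion.
\end{proof}

We can now fix $\varepsilon$ in \eqref{sigma}. Since $N_n\le\frac23N_{n+1}$, Lemma~\ref{upper} shows that for small $\varepsilon$,
\begin{equation}\label{deep}
\sigma_n(\zeta)\le\tfrac34\,\sigma_{n+1}(\zeta)\qquad\text{whenever }\varepsilon N_nh_n(\zeta)\ge1 .
\end{equation}
Integrating the first assertion of Lemma~\ref{upper} along a geodesic gives, for $w$ and $\tilde w$ of heights at least $a/N_{n+1}$,
\begin{equation}\label{step}
|Y_n(w)-Y_n(\tilde w)|\le|w-\tilde w|+C_a\,\ell_{n-1}\,d(w,\tilde w).
\end{equation}

\begin{lem}\label{compare}
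Let $w^\nu,\tilde w^\nu$ be points of level $\nu$, with images $w^k,\tilde w^k$ at level $k$. Let $m\le\nu$, and suppose that these images have heights at least $a/N_k$ for $m<k\le\nu$.
\begin{itemize}
\item[1.] If $\im w^\nu\ge t$, then $\im w^m\gtrsim_at_m^\nu(t)$.
\item[2.] If $|w^\nu-\tilde w^\nu|\le t$, then $|w^m-\tilde w^m|\lesssim_at_m^\nu(t)$.
\end{itemize}
\end{lem}

\begin{proof}
Write $t_k=t_k^\nu(t)$. Both assertions are proved by downward induction. Suppose that $\im w^{k+1}\ge\eta t_{k+1}$ with $\eta\le1$. By Lemma~\ref{lower},
$$u_k(w^{k+1})\ge c_a\ell_{k-1}L_k(\eta t_{k+1})\ge\frac{c_a}{1+\log_2(1/\eta)}\,\ell_{k-1}L_k(t_{k+1}).$$
For small $\eta$ the fraction exceeds $\eta$, and then $\im w^k\ge\eta t_k$.

Next put $\delta_k=|w^k-\tilde w^k|$. Suppose that $\delta_k\le At_k$ for all $k>j$, where $A\ge1$ and $j\ge m$. For $k\ge j$ we have $t_{k+1}\le t_j$, so
$$d(w^{k+1},\tilde w^{k+1})\lesssim_a\log(2+\delta_{k+1}/\ell_k)\le\log A+L_k(t_{k+1})+\log^+(t_j/\ell_{k-1}).$$
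Multiply by $\ell_{k-1}$ and sum over $j\le k<\nu$. Since $L_k\ge\log2$, the first two terms contribute $O((1+\log A)t_j)$. The third contributes $O(t_j)$, because the $\ell_k$ decay geometrically. By \eqref{step}, $\delta_j\le C_a(1+\log A)t_j$. For large $A$ this is at most $At_j$.
\end{proof}

\section{Proof of Theorem 1}

Suppose that $g$ has a Siegel disk $D$. Its boundary lies in the closure of the postsingular set \cite[Theorem 7]{Be}. Hence no $v_j$ belongs to $D$. Let $\phi:\HH\to D\setminus\{0\}$ be the linearizing covering, so that $\phi(z+\alpha)=g(\phi(z))$ and $\phi(z)\sim re^{2\pi iz}$ with $r>0$. It lifts to periodic maps $\phi_N:\HH\to\HH_N$ with $\phi_N(z)-z\to\frac i{2\pi}\log(r_N/r)$ at $i\infty$. They satisfy
\begin{equation}\label{phi}
\iota(\phi_N(z))=G(\phi_N(z+\alpha))=\phi_{N-1}(z).
\end{equation}
We write $\Phi_n=\phi_{N_n}$.

\begin{lem}\label{conv}
$\Phi_n\to\mathrm{id}$ uniformly on every half-plane $\{y\ge y_0\}$ with $y_0>0$.
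\end{lem}

\begin{proof}
The numbers $r_N$ decrease to a limit $r_\infty\ge r$. By Corollary~\ref{rot}, $F_n^1(w)\to w+\alpha$ locally uniformly. Moreover, a subsequence of the $\Pi_n$ converges to a map $\Pi$ that is injective modulo $\ZZ$. Then $\Pi(w+\alpha)=g(\Pi(w))$, so $\Pi(\HH)\subset D$ and $r_\infty\le r$. Thus the mean of $u_{\Phi_n}$ tends to $0$, and the lemma follows from Harnack's inequality.
\end{proof}

The next two statements use the Main Lemma.

\begin{lem}\label{shrink}
For each $R\ge1$ there is $\kappa_R<1$ with the following property. Let $w,w'$ be points of level $n$, of heights at least $1/(RN_n)$, with $|w-w'|\le R/N_n$. Suppose that some point of $\Phi_n(\HH)$ has height at most $\im w+R/N_n$. Then the images of $w$ and $w'$ at any level $m\le n$ are at hyperbolic distance $O_R(\kappa_R^{n-m})$.
\end{lem}

\begin{proof}
The set $\Phi_n(\HH)$ is connected, so it contains a point of height $\im w+(R+3C_0)/N_n$. By Corollary~\ref{rot}, there is a high point $w^*$ with $|w^*-w|\lesssim_R1/N_n$ and $\zeta=\Pi_n(w^*)\in D$. Iterating the Main Lemma gives an integer $b\le\sum_{k\le n}6q_k\le24q_n$ with
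$$\rho_m(\zeta)\le\sigma_m(\zeta)\le\kappa^{n-m}\sigma_n(g^b(\zeta))\,|(g^b)'(\zeta)| .$$
On $U_n$, the pullback of $\sigma_n$ has density $\max(1/y,\varepsilon N_n)\lesssim N_n$. Also $F_n^b(w^*)\in U_n$ and $|(F_n^b)'|\le2$. Hence $\rho_m(\zeta)|\Pi_n'(w^*)|\lesssim\kappa^{n-m}N_n$.

Compose the map from level $n$ to level $m$ with a M\"obius map onto the unit disk, so that the composition $\chi$ vanishes at $w^*$. Then $|\chi'(w^*)|\lesssim\kappa^{n-m}N_n$. The map $\chi$ is univalent on $\{|z-w^*|<1/N_n\}$, because $\Pi_n$ is. By Koebe's theorem, $|\chi|\lesssim\kappa^{n-m}$ on the concentric disk of half the radius. The harmonic measure of this disk, seen from $w$ or $w'$, is at least some $\gamma_R>0$. So $|\chi|\lesssim\kappa^{\gamma_R(n-m)}$ at $w$ and $w'$. By the Schwarz lemma, $|\chi|\le1-c_R$ at these points as well. The lemma follows.
\end{proof}

\begin{pro}\label{floor}
$\im\Phi_m(z)\gtrsim1/N_m$ for all $z\in\HH$ and $m\ge2$.
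\end{pro}

\begin{proof}
Since $\im\Phi_n(z)\ge\im z$, there is a least $n\ge m$ for which $\Phi_n(z)$ is high. Put $w^n=\Phi_n(z)$, and define high points $w^k$ for $k=n-1,\dots,m$ as follows. If $Y_k(w^{k+1})$ is high, let $w^k$ be this point. Otherwise let $w^k$ be the point of height $2C_0/N_k$ vertically above it.

By Lemma~\ref{lower}, $Y_k(w^{k+1})$ has height $\gtrsim1/N_k$. Since $\Phi_k(z)$ is not high, Lemma~\ref{shrink} applies to $w^k$ and $Y_k(w^{k+1})$, with an absolute constant $R$. Their images at level $m$ are thus at distance $O(\kappa_R^{k-m})$. Summing over $k$ gives $d(\Phi_m(z),w^m)\lesssim1$, and $w^m$ is high.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
\emph{Linearizability.} If $\theta$ is Brjuno, then $f_\theta$ is linearizable. Conversely, suppose that $D$ exists. All the points $\Phi_\nu(i)$ have height at least $1$. Lemma~\ref{compare} gives $t_2(1)\lesssim\im\Phi_2(i)<\infty$. By Lemma~\ref{model}, $\alpha$ is Brjuno, and hence so is $\theta$.

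\emph{The boundary is a Jordan curve.} Let $x\in\mathbb R$ and $0<y<\delta$. By Proposition~\ref{floor}, Lemma~\ref{compare} applies to the points $\Phi_\nu(x+iy)$ and $\Phi_\nu(x+i\delta)$, with an absolute constant $a$. For large $\nu$, Lemma~\ref{conv} shows that they are at Euclidean distance at most $\delta$. Letting $\nu\to\infty$, we get for every $n$
\begin{equation}\label{two}
\im\Phi_n\gtrsim t_n(0)\ \text{ on }\HH,\qquad|\Phi_n(x+i\delta)-\Phi_n(x+iy)|\lesssim t_n(\delta).
\end{equation}

Fix $m$. By Lemma~\ref{model}, we can choose $n\ge m$, and then $\delta$, such that
$$t_n(\delta)\le2t_n(0)\le\ell_{m-1}.$$
By \eqref{two}, the two points are at bounded hyperbolic distance at level $n$, and hence at all lower levels. Summing \eqref{step} gives
$$|\Phi_m(x+i\delta)-\Phi_m(x+iy)|\lesssim t_n(\delta)+\sum_{k\ge m}\ell_{k-1}\lesssim1/N_m .$$
Lemma~\ref{shrink} and Proposition~\ref{floor} now yield, for an absolute constant $R$,
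$$d\bigl(\Phi_2(x+i\delta),\Phi_2(x+iy)\bigr)\lesssim\kappa_R^{m-2}\qquad\text{for all }x\in\mathbb R,\ 0<y<\delta .$$
Since $m$ is arbitrary, $\Phi_2(x+iy)$ converges in $\HH$ as $y\to0$, uniformly in $x$. So $\phi=\Pi_2\circ\Phi_2$ extends continuously to $\HH\cup\mathbb R$, with values in $\CC$.

Suppose that $\phi(x)=\phi(x+s)$ for some real $x$ and $s$. Applying the iterates of $g$ shows that this holds for a dense set of $x$, hence for all real $x$. Then $\phi(z)=\phi(z+s)$ on $\HH$, so $s\in\ZZ$. Thus $\partial D$ is a Jordan curve in $\CC$, and so is $\partial\Delta_\theta$. Moreover, $f_\theta$ is conjugate to a rotation on $\overline{\Delta_\theta}$, and in particular is injective there.

\emph{Critical points.} Suppose that $\partial\Delta_\theta$ contains a critical point. Then $v_1\in\partial D$. By Lemma~\ref{heights}, $h_n(v_1)\lesssim1/N_n$, so $\inf\im\Phi_n\lesssim1/N_n$ for all $n$. By \eqref{two}, the ratio $t_n(0)/\ell_{n-1}$ is bounded. By Lemma~\ref{model}, $\alpha$ is Herman, and hence so is $\theta$.

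Conversely, let $\theta$ be Herman. Ghys \cite{Gh} proved that if a Siegel disk with Herman rotation number is bounded by a Jordan curve lying in the domain of the map, then this curve contains a critical point. By symmetry, $\overline{\Delta_\theta}$ therefore contains $\pm(k+\frac12)\pi$ for some $k\ge0$. By Hopf's chord theorem \cite{Ho}, a plane continuum that meets its translate by $(2k+1)\pi$ also meets its translate by $\pi$. So there is a point $z$ with $z,z+\pi\in\overline{\Delta_\theta}$. Since $f_\theta(z+\pi)=f_\theta(-z)$, injectivity forces $z=-\pi/2$. Thus $\pm\pi/2\in\partial\Delta_\theta$. Every other critical point has the same image as one of these two, so it is not in $\overline{\Delta_\theta}$.
\end{proof}

\section{Proof of the Main Lemma}

We keep the notation $\phi,\phi_N,\Phi_n$ of \S7. Of that section we use only \eqref{phi} and Lemma~\ref{conv}.

\subsection{A path from $0$ to the critical value}
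Let $J_\nu$ be the closed vertical half-line above $w_1$ at level $\nu$.

\begin{lem}\label{ray}
There is an absolute constant $a_1>0$ such that, for all $n\le\nu$, the image of $J_\nu$ at level $n$ lies in $\{y\ge a_1/N_n\}$.
\end{lem}

\begin{proof}
Let $w^\nu\in J_\nu$ have height $t$ and images $w^k$. We may assume that $w^n$ is not high. Let $m\le\nu$ be the largest level at which $w^m$ is not high. Then $\im w^m\asymp1/N_m$, by Lemma~\ref{lower} if $m<\nu$ and by Lemma~\ref{heights} if $m=\nu$. We have $|w^\nu-w_1|\le t$, and the image of $w_1$ at each level is $w_1$. So Lemma~\ref{compare} gives
$$|w^m-w_1|\lesssim t_m^\nu(t)\lesssim\im w^m .$$
Hence $d(w^m,w_1)\lesssim1$. By the Schwarz lemma $d(w^n,w_1)\lesssim1$, and so $\im w^n\gtrsim1/N_n$.
\end{proof}

Decrease $a_1$ so that all the $w_j$ at level $n$ have height at least $a_1/N_n$, and put
$$\Omega=\Pi_n(\{y\ge a_1/N_n\})\cup\{0\}.$$
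This is a continuum containing $0$ and all the cone points of $X_{N_n}$.

Fix $\zeta=\phi(z)$, and let $\mathcal C=\phi(z+\mathbb R)$ be the invariant circle through $\zeta$. By Lemma~\ref{conv}, for large $\nu$ the lift $\Phi_\nu(z+\mathbb R)$ is $C^1$-close to a horizontal line. By Lemma~\ref{heights}, all the other lifts of $\mathcal C$ lie below $w_1$. Fix such a $\nu\ge n$. Then $\mathcal R=\Pi_\nu(J_\nu)\cup\{0\}$ is a path from $0$ to $v_1$ which crosses $\mathcal C$ exactly once, transversally, at a point $\zeta^*$. By Lemma~\ref{ray}, $\mathcal R\subset\Omega$.

\subsection{The contraction}
We take $\kappa\ge3/4$. By \eqref{deep}, we may assume that $\sigma_{n-1}(\zeta)=\rho_{n-1}(\zeta)$. Suppose that the inequality of the Main Lemma fails for all $0\le b\le6q$. We shall reach a contradiction if $\kappa$ is close enough to $1$. Write
$$N=N_n,\qquad\zeta_b=g^b(\zeta),\qquad\omega_b=\phi_N(z+b\alpha),\qquad\mathcal D_b(R)=\pi_N(B(\omega_b,R)).$$
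Fix an absolute constant $R_1$ such that a ball of radius $R_1$ has area greater than $24\pi$.

\medskip
\emph{Step 1: the dynamics is almost isometric.} Let $\lambda_k=|\phi_k'|/\im\phi_k$. By \eqref{phi} and the Schwarz lemma, $\lambda_{k-1}(z)\le\min(\lambda_k(z),\lambda_k(z+\alpha))$. Since $N-N_{n-1}\ge6q$, it follows that
$$\lambda_{N_{n-1}}(z)\le\lambda_{N-s}(z+b\alpha)\qquad\text{for }b,s\ge0,\ b+s\le6q .$$
Our assumption says that
$$\kappa\max(1,\varepsilon Nh_n(\zeta_b))\,\lambda_N(z+b\alpha)<\lambda_{N_{n-1}}(z)\qquad\text{for }0\le b\le6q .$$
These two inequalities have two consequences. First, $h_n(\zeta_b)\le2/(\varepsilon N)$. Second, for $b+s\le6q$, the hyperbolic derivatives of $\iota^s$ at $\omega_b$ and of $G^s$ at $\omega_{b+s}$ both exceed $\kappa$. Note also that $\iota^s(\omega_b)=G^s(\omega_{b+s})$.

Let $R_2$ be a large absolute constant, fixed in Step 2. By compactness, if $\kappa$ is close to $1$, both maps are injective and close to isometries on the balls of radius $R_2$ about these points. The map $(G^s)^{-1}\circ\iota^s$ is a lift of $g^s$. Hence
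\begin{equation}\label{push}
g^s(\mathcal D_b(R))\subset\mathcal D_{b+s}(R+1)\qquad\text{for }b+s\le6q,\ R\le R_2-2 .
\end{equation}

\medskip
\emph{Step 2: $\mathcal D_b(2R_1+1)\cap\Omega=\emptyset$ for $b\le4q$.} The critical points of $\iota^{2q}$ include all the lifts of the $v_j$ with $N-M<j\le N$. By Lemma~\ref{heights}, each point of the strip $a_1/N\le y\le2/(\varepsilon N)$ is within an absolute distance $R_0$ of one of them. Take $R_2=R_0+2R_1+5$.

The ball $B(\omega_b,R_2)$ contains no critical point of $\iota^{2q}$. So $B(\omega_b,2R_1+1)$ misses the $\Gamma_N$-orbit of the strip. Since $h_n(\zeta_b)\le2/(\varepsilon N)$ and the ball is connected, it misses the whole orbit of $\{y\ge a_1/N\}$.

\medskip
\emph{Step 3: $\pi_N$ is injective on $B(\omega_b,R_1)$ for $b<q$.} Otherwise $\mathcal D_b(R_1)$ contains a closed curve $\beta$ which is not contractible in $\CC\setminus\Omega$. As $\Omega$ is a continuum containing $0$, the curve $\beta$ has nonzero winding number about $0$. By \eqref{push} and Step 2, it avoids $g^{-1}(\Omega)$.

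On the other hand, take an arc in $\Omega$ from $0$ to $v_1$. By (S2) and (S3), successive lifts of this arc fit together into a path that starts at $0$ and passes through infinitely many critical points. This path is unbounded and lies in $g^{-1}(\Omega)$, so it must meet $\beta$. This is a contradiction.

\medskip
\emph{Step 4: two points of the orbit are close.} The area of $X_N$ is $\pi N\le24\pi q$. By Step 3, two of the sets $\mathcal D_b(R_1)$ with $0\le b<q$ intersect. So there are distinct $b,b'<q$ and a path $\beta\subset\mathcal D_b(2R_1)$ from $\zeta_{b'}$ to $\zeta_b$. By \eqref{push} and Step 2, $g^s(\beta)$ avoids $\Omega$ for $0\le s\le3q$.

Let $I$ be the positively oriented arc of $\mathcal C$ from $\zeta_b$ to $\zeta_{b'}$. Let $W_s(p)$ be the winding number of the closed curve $g^s(I\cup\beta)$ about $p$. Put $e_s=1$ if $\zeta^*\in g^s(I)$, and $e_s=0$ otherwise. Counting crossings with $\mathcal R$ gives
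\begin{equation}\label{wind}
W_s(0)-W_s(v_1)=e_s\qquad(0\le s\le3q).
\end{equation}
In the coordinate $\phi$, both $I$ and its complement in $\mathcal C$ have length at least $\ell_{n-1}$. The point $\zeta^*$ is not an endpoint of $g^s(I)$, since it lies in $\Omega$. Apply Lemma~\ref{chain} to $z_j=j\alpha$ with $\delta=\ell_{n-1}$. It shows that $e_s$ takes both values $0$ and $1$ for $1\le s\le2q$.

\medskip
\emph{Step 5: parity.} Both $g-v_1$ and $g(z)/z$ are squares of entire functions. So for $s\ge1$ the number $W_s(v_1)$ is even, and $W_s(0)\equiv W_{s-1}(0)\pmod2$. By \eqref{wind}, $e_s$ is constant for $1\le s\le2q$. This contradicts Step 4. The Main Lemma is proved, and with it Theorem~\ref{thm1}. \qed

\subsection{Proof of Theorem~\ref{thm2}}
Take $g_\tau(z)=e^{2\pi i\tau}(z-z^2/4)$ and $\alpha=\theta$. Then (S1) and (S2) hold, so \S\S4--6 are unchanged. So is \S7, except that there is no need to lift by $z\mapsto z^2$ or to use the chord theorem. It is enough to prove the Main Lemma for $n\ge n_0(\alpha)$, since we may then start the levels at $n_0$. Only Steps 3 and 5 have to be replaced.

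By the Mother Hedgehog Theorem of Dudko and Lyubich \cite[\S1.1]{DL}, there is a full continuum $K$, containing $0$ and the critical point $2$, such that $g:K\to K$ is a homeomorphism. Since $\partial D\subset K$, we have $D\subset K$. Since $g(4)=g(0)$, we have $4\notin K$.

Consider the closed curve $I\cup\beta$ of Step 4, or the closed curve $\beta$ of Step 3. In the second case we put $I=\emptyset$ and $e_s=0$, and \eqref{wind} still holds. Let $s<3q$.

We claim that $|W_s(4)|\le C_\alpha$. The function $\arg(z-4)$ has a bounded continuous branch on $K$, which controls the contribution of $g^s(I)$. The path $g^s(\beta)$ is the projection of a path in $B(\omega_{b+s},2R_1+1)$. By \eqref{push}, $\pi_N$ omits $0$ and $4$ on $B(\omega_{b+s},2R_1+2)$, and it maps the center into $K$. Schottky's theorem then bounds the contribution of $g^s(\beta)$. This proves the claim.

The lift of $\mathcal R$ that starts at $4$ ends at $2$. It avoids $g^s(\beta)$, because $g^{s+1}(\beta)$ avoids $\mathcal R$. It also avoids $\mathcal C$, because its part lying over the closed disk bounded by $\mathcal C$ is in the component of $g^{-1}(D)$ containing $4$. So $W_s(2)=W_s(4)$. Factoring $g$ and $g-v_1$ gives
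$$W_{s+1}(0)=W_s(0)+W_s(4),\qquad W_{s+1}(v_1)=2W_s(4).$$
Together with \eqref{wind}, this yields
$$W_{s+1}(0)=2W_s(0)-e_{s+1},\qquad|W_s(0)|\le C_\alpha+1 .$$

In Step 3 we get $W_s(0)=2^sW_0(0)$ with $W_0(0)\ne0$, which is impossible for large $q$. In Step 5, any value of $W_s(0)$ outside $\{0,1\}$ would grow exponentially. So for large $q$ we have $W_s(0)\in\{0,1\}$ for all $s\le2q$. The recursion then forces $e_{s+1}=W_{s+1}(0)=W_s(0)$ for $s<2q$. Thus $e_s$ is constant for $1\le s\le2q$, which contradicts Step 4. \qed

\end{document}
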